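\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\allowdisplaybreaks

\begin{document}

\title{Universality in total variation for the whole spectrum\\ of large signal-plus-noise matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
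\maketitle

\begin{abstract}
Let $Y=R+X$ be an $M\times N$ matrix with $M/N\to c\in(0,1)$, where the signal $R$ is deterministic and the noise $X$ has i.i.d.\ entries with a smooth density. The signal may have full rank and need not be diagonal; we ask that it be bounded and that its singular values be strictly subcritical. We study the joint law of all singular values of $Y$. For any two noise distributions, these laws are mutually contiguous and can be coupled to within $O(1/N)$, uniformly in the index. Their total variation distance tends to zero if and only if the fourth moments of the noise agree. The same holds for deformed Wigner matrices. When $R=0$, the likelihood ratio of the whole spectrum with respect to the Wishart ensemble or the GOE is asymptotically an explicit function of two traces. We also show that no test based on the spectrum can consistently detect a subcritical spike on top of a full-rank signal.
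\end{abstract}

\section{Introduction}
We consider the data matrix
\begin{equation}\label{model}
Y=R+X,
\end{equation}
in which $R$ is a deterministic signal of arbitrary rank and $X$ is a noise matrix with independent entries. The limiting spectral distribution of $YY^*$ was found in \cite{DS}, and the location of its eigenvalues was studied in \cite{LV}. Zhang and Pan \cite{ZP} proved that the largest eigenvalue has Tracy--Widom fluctuations when $R$ is diagonal. They left open the case of a general signal with non-Gaussian noise, and the study of spikes on top of a full-rank signal. Further work on the edge of this model includes \cite{DY,HHB}.

Results of this kind say that a certain statistic of the spectrum does not feel the distribution of the noise. The general theory of universality has the same form. The four moment theorem \cite{TV} and the dynamical method \cite{ESY,BEYY} treat a bounded number of eigenvalues or local correlation functions. Statistics that involve all eigenvalues at once, such as extreme gaps \cite{Bou} or the maximum of the characteristic polynomial \cite{BLZ}, have needed separate arguments. Linear spectral statistics, on the other hand, do feel the noise, through its fourth moment \cite{BY05,PZ,LP}. One would like to know whether anything else in the spectrum does.

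We show that, for smooth noise, the fourth moment is all that the spectrum sees. If two noise distributions have the same fourth moment, the joint laws of all singular values merge in total variation. Universality then holds for every measurable statistic simultaneously. If the fourth moments differ, the two laws are still mutually contiguous, so every property that holds with probability tending to one for Gaussian noise holds for general noise. For sample covariance and Wigner matrices we compute the likelihood ratio, which involves only two traces. These statements are special to the spectrum: the laws of the matrices themselves are asymptotically singular as soon as the noise distributions differ.

The closest results known to us are the approximate transport maps of \cite{BFG,Shc,FG}. They compare whole spectra for invariant ensembles, whose densities are explicit. We know of no earlier comparison in total variation for the spectra of matrices with independent entries and proportional dimensions. On the statistical side, contiguity below the Baik--Ben Arous--P\'ech\'e (BBP) threshold is known for spikes added to Gaussian white noise \cite{OMH,MRZ}, and the best tests based on linear statistics over a general covariance background were found in \cite{Dob}. We obtain contiguity over a full-rank signal, with non-Gaussian noise.

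The proof has two steps. The first gives the noise a Gaussian component of constant size. The reverse heat flow of \cite{EPRSY} provides a component of size $N^{-\epsilon}$, and we enlarge it by a Lindeberg replacement that works for an arbitrary bounded measurable function of the spectrum. The main new point is Lemma \ref{signs}. After Gaussian smoothing, the derivative tensors of such a function are bounded in Hilbert--Schmidt norm and are invariant under sign changes of the singular vectors. Averaging over the signs makes each entrywise derivative small, under a very weak delocalization bound.

In the second step we run two Dyson Brownian motions with the same noise, as in \cite{BEYY,LSY}, and apply a maximum principle, as in \cite{BY17,Bou}. The distance between the two flows is controlled by finitely many linear statistics of the initial data, up to a small error. For Wigner matrices, estimates of this type with sharper errors appear in \cite{Bou,BLZ}. A distance $o(1/N)$ between all pairs of eigenvalues is exactly what a last piece of Gaussian noise can absorb in total variation. The only local law we use is the one at distance $N^{-\delta}$ from the spectrum \cite{EKS}.

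Some regularity of the noise is necessary, since a discrete noise gives a discrete spectral law. We do not try to find the weakest such condition. We do not treat rectangular matrices with $M/N\to1$, and we identify the likelihood ratio only for $R=0$.

Section 2 states the results and Section 3 collects the tools. Section 4 derives the theorems from three propositions, which are proved in Sections 5, 6 and 7. Section 8 proves the a priori estimates.

\section{Main Results}
\subsection{The model}
Let $\xi_{ij}$ be i.i.d.\ real random variables with law $\nu$. We treat two versions of \eqref{model} together.
\begin{itemize}
\item[(R)] $R$ is a real $M\times N$ matrix with singular values $d_1\ge\dots\ge d_M$, and $X_{ij}=N^{-1/2}\xi_{ij}$. The spectrum $\lambda(Y)=(\lambda_1\ge\dots\ge\lambda_M)$ is the vector of singular values of $Y$.
\item[(S)] $M=N$, $R$ is real symmetric with eigenvalues $d_1\ge\dots\ge d_N$, and $X$ is symmetric with $X_{ij}=N^{-1/2}\xi_{ij}$ for $i<j$ and $X_{ii}=(2/N)^{1/2}\xi_{ii}$. The spectrum $\lambda(Y)$ is the ordered vector of eigenvalues.
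\end{itemize}
We denote by $P_{R,\nu}$ the law of $\lambda(Y)$ on $\R^M$, by $\gamma_t$ the centered Gaussian law of variance $t$, and we put $\gamma=\gamma_1$. Thus $P_{0,\gamma}$ comes from the Wishart ensemble in (R) and from the GOE in (S).

\begin{assumption}\label{as1}
The law $\nu$ does not depend on $N$. It has mean $0$, variance $1$, finite moments of all orders, and a density $p\in C^\infty(\R)$ with $\int_{\{p>0\}}|p^{(k)}/p|^q\,p\,dx<\infty$ for all $k,q\ge1$.
\end{assumption}
This covers densities $e^{-V}$ with finite moments for which all derivatives of $V$ grow at most polynomially. It also covers every standardized law with finite moments and a Gaussian component.

\begin{assumption}\label{as2}
In model (R), $c_N:=M/N\to c\in(0,1)$.
\end{assumption}

For real $x$ and $\tau\ge0$ define, in model (S),
\[
\Theta_\tau(x)=\frac1N\sum_j\frac1{(x-d_j)^2+\tau^2},
\]
and in model (R), with $\Delta_j=(x^2-d_j^2)^2+\tau^2$,
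\[
\Theta_\tau(x)=\frac1N\sum_j\frac{d_j^2}{\Delta_j}+\Big(\frac1N\sum_j\frac1{\Delta_j}\Big)^{1/2}\Big(1-c_N+\frac1N\sum_j\frac{x^4}{\Delta_j}\Big)^{1/2}.
\]

\begin{assumption}\label{as3}
There is a constant $\tau\in(0,1)$ such that, for all large $N$, $\|R\|\le\tau^{-1}$ and $\Theta_\tau(d_i)\ge1+\tau$ for every $i$.
\end{assumption}

\begin{Rem}
The solution $x>d_1$ of $\Theta_0(x)=1$ is the BBP threshold of the background $R$. In (R), its square is the point $\xi_r$ of \cite{ZP}. Assumption \ref{as3} thus extends the gap condition that \cite{ZP} imposes on $d_1$ to all the $d_i$. It holds for $R=0$. More generally, it holds for bounded $R$ if there are $c'>0$ and $\alpha<2$ such that $\min_i\#\{j:|d_j-d_i|\le\ell\}\ge c'N\ell^\alpha$ for each $\ell\in(0,1)$ and large $N$. Nothing is assumed about the singular vectors of $R$, and the limiting spectrum may have several components and cusps. A condition of this kind is needed, because a supercritical spike with localized vectors has non-universal fluctuations.
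\end{Rem}

\subsection{Universality of the whole spectrum}
Two sequences of laws $P,P'$ are mutually contiguous if $P(B_N)\to0$ is equivalent to $P'(B_N)\to0$ for every sequence of Borel sets $B_N$.

\begin{Th}\label{main}
Suppose that $\nu$ and $\nu'$ satisfy Assumption \ref{as1} and that Assumptions \ref{as2} and \ref{as3} hold. In both models (R) and (S):
\begin{itemize}
\item[(i)] $P_{R,\nu}$ and $P_{R,\nu'}$ are mutually contiguous;
\item[(ii)] there are couplings of $\lambda\sim P_{R,\nu}$ and $\lambda'\sim P_{R,\nu'}$ under which $N\max_i|\lambda_i-\lambda_i'|$ is tight;
\item[(iii)] $\TV(P_{R,\nu},P_{R,\nu'})\to0$ if and only if $\int x^4\,d\nu=\int x^4\,d\nu'$.
\end{itemize}
\end{Th}

\begin{Rem}
Third moments need not match in (iii). By (i), every function of the spectrum that is tight, or converges in probability to a constant, for Gaussian noise does so for general noise. The law $P_{R,\gamma}$ depends only on the $d_i$, and $N^{-1}\ll N^{-2/3}$. Hence (ii) carries the Tracy--Widom theorem of \cite{ZP} over to non-diagonal signals under our assumptions.
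\end{Rem}

Now let $R=0$ and $\kappa=\int x^4\,d\nu-3$. For a statistic $S$ of the spectrum, let $[S]$ be $S$ minus its expectation under $P_{0,\gamma}$. Define
\begin{align*}
\text{(R):}\quad&\zeta_2=\frac{[\Tr YY^*]}{\sqrt{2c_N}},&&\zeta_4=\frac{[\Tr(YY^*)^2-2(1+c_N)\Tr YY^*]}{2c_N},&&m=\frac\kappa2;\\
\text{(S):}\quad&\zeta_2=\frac{[\Tr Y^2]}2,&&\zeta_4=\frac{[\Tr Y^4-4\Tr Y^2]}{\sqrt8},&&m=\frac\kappa{\sqrt8}.
\end{align*}
Under $P_{0,\gamma}$ the pair $\zeta=(\zeta_2,\zeta_4)$ converges in law to $\gamma^{\otimes2}$. Put
\[
\pi_\kappa(v_2,v_4)=\Big(1+\frac\kappa2\Big)^{-1/2}\exp\Big(\frac{\kappa\,v_2^2}{2(2+\kappa)}+mv_4-\frac{m^2}2\Big).
\]

\begin{Th}\label{null}
Under Assumptions \ref{as1} and \ref{as2},
\[
\frac{dP_{0,\nu}}{dP_{0,\gamma}}-\pi_\kappa(\zeta_2,\zeta_4)\longrightarrow0\quad\text{in $P_{0,\gamma}$-probability}.
\]
In particular, $\TV(P_{0,\nu},P_{0,\gamma})\to\frac12\int|\pi_\kappa-1|\,d\gamma^{\otimes2}$.
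\end{Th}

In other words, the spectrum of a Wigner matrix is asymptotically a GOE spectrum reweighted by a function of $\Tr Y^2$ and $\Tr Y^4$. The same is true for sample covariance matrices and the Wishart ensemble.

\subsection{Dependence on the signal}
Let $\|\cdot\|_*$ be the nuclear norm.

\begin{Th}\label{signal}
Let $\nu,\nu'$ satisfy Assumption \ref{as1} and let Assumption \ref{as2} hold. Suppose that $\|R-R'\|_*$ is bounded and that every matrix on the segment $[R,R']$ satisfies Assumption \ref{as3} with the same $\tau$. Then (i) and (ii) of Theorem \ref{main} hold for $P_{R,\nu}$ and $P_{R',\nu'}$.
\end{Th}

\begin{Rem}
Let $R$ satisfy Assumption \ref{as3}. Obtain $R'$ by raising $d_1$ to a value $\theta$ with $\Theta_0(\theta)\ge1+\epsilon$, for a fixed $\epsilon>0$. Then Theorem \ref{signal} applies with a smaller $\tau$, because $\Theta_0$ decreases on $(d_1,\infty)$ and $\Theta_\tau$ is continuous and changes by $o(1)$ when one $d_j$ is moved. So below the BBP threshold of the background, no test based on the spectrum detects the spike with both error probabilities tending to zero, even when $R$ and $\nu$ are known.
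\end{Rem}

\section{Preliminaries}
We write $c,C$ for positive constants that do not depend on $N$. An event holds with high probability (w.h.p.) if its probability is $1-O(N^{-D})$ for every $D$.

\subsection{Linearization and a priori estimates}
In (R) we identify an $M\times N$ matrix $Y$ with $H=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, and $\cH$ is the space of such matrices. In (S) we put $H=Y$, and $\cH$ is the space of symmetric matrices. Let $n$ be the size of $H$ and let $A\in\cH$ correspond to $R$. For the inner product $\langle B,B'\rangle=\frac12\Tr BB'$, an orthonormal basis of $\cH$ is given by $E_e=E_{ab}+E_{ba}$ for pairs $e=(a,b)$ with $a<b$ and, in (S), by $E_e=\sqrt2E_{aa}$. In (R) only the pairs with $a\le M<b$ occur. In both models
\begin{equation}\label{H}
H=A+N^{-1/2}\sum_e\xi_eE_e .
\end{equation}
We write $W$ for the noise term when the $\xi_e$ are standard Gaussian. A \emph{configuration} is a vector $a_1>\dots>a_M$, with $a_M>0$ in (R). We denote by $D(a)\in\cH$ the element given by the (rectangular) diagonal matrix with entries $a_i$. Let $\bu_1,\dots,\bu_M\in\R^M$ be orthonormal left singular vectors of $Y$ in (R), and orthonormal eigenvectors in (S).

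Put $s_*=(1+\tau/4)^{-1}$. We call \eqref{H} \emph{admissible} if the following holds: $A$ satisfies Assumption \ref{as3}; the $\xi_e$ are independent and centered, with a common variance $s\in[s_*,1]$; and their densities and moments are bounded by fixed constants.

\begin{Lemma}\label{apriori}
There are constants $\delta\in(0,1/20)$, $c_0>0$ and $L$, depending only on the bounds in this definition, such that an admissible $H$ has the following properties w.h.p. Here $I=[c_0,L]$ in (R) and $I=[-L,L]$ in (S).
\begin{itemize}
\item[(a)] The configuration $a=\lambda(H)$ is \emph{regular}, meaning that all $a_i$ lie in $I$ and
\begin{equation}\label{reg}
\frac1N\sum_j\frac1{(a_i-a_j)^2+\ell^2}\ge c_0\ell^{-1/2}\qquad\text{for all $i$ and }N^{-\delta}\le\ell\le1 .
\end{equation}
\item[(b)] The vectors $\bu_i$ of every $H'\in\cH$ with $\|H'-H\|\le N^{-1/5}$ satisfy $\max_i\|\bu_i\|_\infty^2\le CN^{-\delta}$.
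\end{itemize}
\end{Lemma}
The proof is in Section 8. Up to a change of $c_0$ and $L$, property (a) is stable when $H$ moves by $N^{-1}$ in norm. By a union bound over a polynomial grid, it therefore holds w.h.p.\ simultaneously along each of the H\"older continuous paths of admissible matrices used below.

\subsection{An algebraic lemma}
In (R) let $B_{11},B_{12},B_{21},B_{22}$ be the blocks of an $n\times n$ matrix $B$, and let $\Pi(B)$ be its off-diagonal part. In (S) let $B_{11}=\Pi(B)=B$. Then
\[
\cS[B]:=\E[WBW]=\cS_0[B]+N^{-1}\Pi(B^T),
\]
where $\cS_0[B]=N^{-1}\operatorname{diag}\big((\Tr B_{22})I_M,(\Tr B_{11})I_N\big)$ in (R) and $\cS_0[B]=N^{-1}(\Tr B)I_N$ in (S).

A \emph{block scalar} is a matrix $\Omega=\operatorname{diag}(\omega_1I_M,\omega_2I_N)$ in (R); we then put $w=\omega_1\omega_2$, and $\hat x=x^2$ for real $x$. In (S) it is a matrix $\Omega=wI_N$; we then put $\omega_1=\omega_2=w$ and $\hat x=x$. Define $\Theta(w)$ like $\Theta_0(x)$, with $|w-\hat d_j|^2$ in the denominators and with $|w|^2$ in place of $x^4$.

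\begin{Lemma}\label{alg}
Let $A\in\cH$ have spectrum $(d_j)$, let $\Omega$ be a block scalar with $\im\omega_1\ge\im\omega_2>0$, and let $\Gamma=(\Omega-A)^{-1}$. If $s\,\cS_0[-\im\Gamma]\le\vartheta\im\Omega$, then
\[
s\,\Theta(w)\le\vartheta,\qquad s\,|N^{-1}\Tr\Gamma_{11}|^2\le\vartheta .
\]
In particular $N^{-1}\sum_j|w-\hat d_j|^{-2}\le C(s,\vartheta)$.
\end{Lemma}
\begin{proof}
We have $-\im\Gamma=\Gamma(\im\Omega)\Gamma^*$, which settles (S). In (R), put $k_{bb'}=N^{-1}\|\Gamma_{bb'}\|_F^2$. The hypothesis reads
\[
sk_{22}\im\omega_2\le(\vartheta-sk_{12})\im\omega_1,\qquad sk_{11}\im\omega_1\le(\vartheta-sk_{12})\im\omega_2 .
\]
The second inequality gives $sk_{11}\le\vartheta$, and $|N^{-1}\Tr\Gamma_{11}|^2\le k_{11}$. The product of the two gives $s(k_{12}+\sqrt{k_{11}k_{22}})\le\vartheta$. The bracket equals $\Theta(w)$, because $\Gamma_{11}=\omega_2(w-RR^*)^{-1}$, $\Gamma_{12}=(w-RR^*)^{-1}R$ and $\Gamma_{22}=\omega_1(w-R^*R)^{-1}$. The last claim uses $1-c_N\ge c>0$.
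\end{proof}

\subsection{Linear statistics}
For $k\in\mathbb Z$ let $T_k(H)=\Tr\exp(\mathrm i\pi kH/4L)$. For two configurations put
\[
\fD(a,b)=\sum_{k\in\mathbb Z}(1+|k|)^{-8}\,|T_k(D(a))-T_k(D(b))| ,
\]
and write $\fD(H,H')=\fD(\lambda(H),\lambda(H'))$. Suppose that $a$ and $b$ lie in the interval $I'=[c_0/2,2L]$ in (R), or $I'=[-2L,2L]$ in (S). A function $f\in C^8(I')$ has an $8L$-periodic extension of comparable norm, which we take even in (R). Its Fourier series gives
\begin{equation}\label{test}
\Big|\sum_if(a_i)-\sum_if(b_i)\Big|\le C\|f\|_{C^8(I')}\,\fD(a,b).
\end{equation}

For Theorem \ref{null} we use the central limit theorem for linear statistics \cite{BS,BY05,PZ,LP} in the following form.

\begin{Lemma}\label{clt}
Let $A=0$ and let the $\xi_e$ be i.i.d.\ with a fixed law that has mean $0$, variance $1$, finite moments and fourth cumulant $\kappa>-2$. For finitely many entire functions $f$, the variables $\Tr f(H)-\E\Tr f(W)$ converge in law, jointly with $\zeta(H)$, to a Gaussian vector. The limit of $\zeta(H)$ has law $\pi_\kappa\gamma^{\otimes2}$, and the conditional law of the other coordinates given this pair does not depend on the law of the entries.
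\end{Lemma}
This is the usual statement written in the Chebyshev basis. The limiting Chebyshev traces are independent, and $\kappa$ enters only the variance of $\zeta_2$ and the mean of $\zeta_4$.

\subsection{The flow}
Let $B_1,\dots,B_M$ be independent standard Brownian motions. Consider
\begin{equation}\label{dbm}
\begin{aligned}
\text{(R):}\quad dx_i&=\frac{dB_i}{\sqrt N}+\frac1{2N}\Big[\sum_{j\ne i}\Big(\frac1{x_i-x_j}+\frac1{x_i+x_j}\Big)+\frac{N-M}{x_i}\Big]dt,\\
\text{(S):}\quad dx_i&=\frac{\sqrt2\,dB_i}{\sqrt N}+\frac1N\sum_{j\ne i}\frac{dt}{x_i-x_j}.
\end{aligned}
\end{equation}
From every initial configuration there is a unique strong solution, and it remains a configuration. It has the law of the spectrum of a Brownian motion in $\cH$ started at any matrix with that spectrum; see \cite{Bru} and \cite[Section 4.3]{AGZ}. Its transition kernel $K_t(a,\cdot)$ is the law of $\lambda(D(a)+\sqrt tW)$.

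Suppose that $\|a-b\|_\infty\le u/N$. Then $D(a)+\sqrt tW$ and $D(b)+\sqrt tW$ are Gaussian vectors whose means are at most $u/\sqrt t$ standard deviations apart. Hence, by Pinsker's inequality and the Cauchy--Schwarz inequality, for every Borel set $B$,
\begin{equation}\label{shift}
\TV\big(K_t(a,\cdot),K_t(b,\cdot)\big)\le u/\sqrt t,\qquad K_t(a,B)\le e^{u^2/2t}K_t(b,B)^{1/2}.
\end{equation}

\section{Comparison and Proof of Theorems \ref{main}, \ref{null} and \ref{signal}}
\subsection{Three propositions}
The first proposition gives the noise a Gaussian component of constant size.

\begin{Prop}\label{P1}
Under Assumptions \ref{as1}--\ref{as3}, for every sufficiently small constant $t_0>0$ there is a law $\mu$ with a bounded density and finite moments such that $\mu*\gamma_{2t_0}$ has the same first four moments as $\nu$ and
\[
\TV(P_{R,\nu},P_{R,\mu*\gamma_{2t_0}})\le C/N .
\]
The law $\mu$ depends only on $\nu$, $\tau$, $c$ and $t_0$.
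\end{Prop}

Let $R,R'$ be as in Theorem \ref{signal}; the case $R=R'$ is allowed. Fix $t_0\le(1-s_*)/2$ small enough for both $\nu$ and $\nu'$, and let $\mu,\mu'$ be the corresponding laws. If $\nu'=\gamma$ we take $\mu'=\gamma_{1-2t_0}$. Let $H_0$ and $H_0'$ be the matrices \eqref{H} with signals $A,A'$ and i.i.d.\ entries of laws $\mu,\mu'$. They are admissible, with $s=1-2t_0$.

\begin{Prop}\label{P2}
\begin{itemize}
\item[(a)] $\E|T_k(H_0)-\E T_k(H_0')|\le C(1+|k|)^5$, and the same holds with $H_0'$ in place of $H_0$. In particular $\E\fD(H_0,H_0')\le C$ for every coupling.
\item[(b)] If $A=A'$ and $\mu,\mu'$ have the same fourth moment, there are couplings with $\fD(H_0,H_0')\to0$ in probability.
\item[(c)] There are a constant $c_1>0$ and a deterministic $\bar\lambda\in\R^M$ such that $\lambda(H_0)$ and $\lambda(H_0')$ are within $N^{-c_1}$ of $\bar\lambda$ in $\|\cdot\|_\infty$ with probability $1-o(1)$.
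\end{itemize}
\end{Prop}

\begin{Prop}\label{P3}
Let $x(0)=\lambda(H_0)$, and let $y(0)$ be a random configuration on the same probability space. Suppose that $\fD_0:=\fD(x(0),y(0))$ is tight and that $\|x(0)-y(0)\|_\infty\le2N^{-c_1}$ with probability $1-o(1)$. Let $x(t)$ and $y(t)$ solve \eqref{dbm} with the same Brownian motions, independent of the initial data. Then $\|x(t)-y(t)\|_\infty$ is non-increasing, and with probability $1-o(1)$,
\[
N\|x(t_0)-y(t_0)\|_\infty\le C\,\fD_0+o(1).
\]
The constant $C$ does not depend on $y(0)$ or on the coupling.
\end{Prop}

Applying \eqref{shift} on the time interval $[t_0,2t_0]$, we obtain in the setting of Proposition \ref{P3}
\begin{equation}\label{tvD}
\TV\big(\operatorname{Law}x(2t_0),\operatorname{Law}y(2t_0)\big)\le C\,\E\min(1,\fD_0)+o(1).
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{signal}}
Take $y(0)=\lambda(H_0')$. By Proposition \ref{P2}(a) and (c), Proposition \ref{P3} applies to every coupling. By Proposition \ref{P1}, the laws of $x(2t_0)$ and $y(2t_0)$ are within $C/N$ of $P_{R,\nu}$ and $P_{R',\nu'}$ in total variation. This proves (ii).

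Given $\epsilon>0$, there is $u$ such that $\|x(t_0)-y(t_0)\|_\infty\le u/N$ with probability at least $1-\epsilon$ for large $N$. By \eqref{shift} and Jensen's inequality,
\[
\mathbb P(x(2t_0)\in B)\le\epsilon+e^{u^2/2t_0}\,\mathbb P(y(2t_0)\in B)^{1/2}
\]
for every $B$, and the same holds with $x$ and $y$ exchanged. This proves (i), and with it Theorem \ref{signal}.

If $\nu$ and $\nu'$ have the same fourth moment, so do $\mu$ and $\mu'$. The ``if'' part of (iii) then follows from Proposition \ref{P2}(b) and \eqref{tvD}. For the converse, write $A=\sum_eA_eE_e$ and let $m_j$ be the moments of $\nu$. The spectral statistic $\frac12\Tr H^2=\sum_e(A_e+N^{-1/2}\xi_e)^2$ has a mean that does not depend on $\nu$, and its variance is
\[
\frac4N\sum_eA_e^2+\frac{4m_3}{N^{3/2}}\sum_eA_e+(m_4-1)\frac{\dim\cH}{N^2}.
\]
The middle term is $O(N^{-1/2})$, because $\|A\|\le C$. The centered fourth moment of the statistic is bounded, by Rosenthal's inequality. So if the total variation distance tends to zero, the two variances are asymptotically equal, and $m_4$ is the same for $\nu$ and $\nu'$. \qed

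\subsection{Proof of Theorem \ref{null}}
Let $\varrho=\sqrt{1-2t_0}$. The entries of $H_0/\varrho$ have unit variance and fourth cumulant $\hat\kappa=\kappa/\varrho^4$, and $\hat\kappa>-2$ because they have a density. Let $W_0$ be an independent copy of $W$, and put $H_0'=\varrho W_0$ and $H^\gamma=\varrho W_0+\sqrt{2t_0}\,W$. Then $\lambda(H^\gamma)\sim P_{0,\gamma}$.

Fix $\epsilon\in(0,1/2)$. Choose $K$ so that $g=\min(\pi_{\hat\kappa},K)$ satisfies $\int g\,d\gamma^{\otimes2}\ge1-\epsilon$. Reweight the law of $W_0$ by the bounded density $g(\zeta(W_0))/\E g(\zeta(W_0))$, and let $y(0)=\lambda(\varrho W_0)$ under the new law. By Lemma \ref{clt}, for each $k_0$ the centered vectors $(T_k)_{|k|\le k_0}$ of $x(0)$ and $y(0)$ have limit laws within $\epsilon$ of each other in total variation. By Proposition \ref{P2}(a), the terms with $|k|>k_0$ contribute $O(Kk_0^{-2})$ to $\E\fD_0$. So there are couplings with $\limsup\E\min(1,\fD_0)\le2\epsilon$. Proposition \ref{P2}(a) and (c) survive a bounded reweighting, so \eqref{tvD} applies. The law of $y(2t_0)$ is that of $\lambda(H^\gamma)$ under the reweighting. Together with Proposition \ref{P1} this gives
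\begin{equation}\label{dens}
\limsup_N\E\Big|\frac{dP_{0,\nu}}{dP_{0,\gamma}}(\lambda(H^\gamma))-\E\big[g(\zeta(W_0))\,\big|\,\lambda(H^\gamma)\big]\Big|\le C\epsilon .
\end{equation}

It remains to compute the conditional expectation. Given $H^\gamma$, let $W_0'$ be a conditionally independent copy of $W_0$. The entries of $W_0$ and $W_0'$ have correlation $\varrho^2$ with each other and correlation $\varrho$ with those of $H^\gamma$. The variable $\zeta_2(W)$ lies in the second Wiener chaos. The variable $\zeta_4(W)$ lies in the fourth chaos up to $o(1)$ in $L^2$. Indeed, the second-chaos part of the quartic trace is the centered version of
\[
2(1+c_N+N^{-1})\Tr YY^*\quad\text{in (R)},\qquad(4+6N^{-1})\Tr Y^2+2N^{-1}(\Tr Y)^2\quad\text{in (S)}.
\]
Each $\zeta_j$ is asymptotically standard Gaussian. By the Peccati--Tudor theorem \cite[Theorem 6.2.3]{NP}, a vector of chaos elements with asymptotically Gaussian coordinates and converging covariances is asymptotically Gaussian. This applies to $(\zeta(W_0),\zeta(W_0'),\zeta(H^\gamma))$. In the limit the two values $j=2,4$ are independent, and the correlations for $\zeta_j$ are $\varrho^{2j}$ and $\varrho^j$. So in the limit the first two pairs are conditionally independent given the third. With independent standard Gaussians $\chi,\chi'$, define
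\[
\bar g(v_2,v_4)=\E\,g\big(\varrho^2v_2+\sqrt{1-\varrho^4}\,\chi,\ \varrho^4v_4+\sqrt{1-\varrho^8}\,\chi'\big).
\]
Since $g$ is bounded and continuous,
\[
\E\big(\E[g(\zeta(W_0))\mid H^\gamma]-\bar g(\zeta(H^\gamma))\big)^2=\E\big[\big(g(\zeta(W_0))-\bar g(\zeta(H^\gamma))\big)\big(g(\zeta(W_0'))-\bar g(\zeta(H^\gamma))\big)\big]\to0 .
\]
We may therefore replace the conditional expectation in \eqref{dens} by $\bar g(\zeta(H^\gamma))$. The map $g\mapsto\bar g$ is a contraction of $L^1(\gamma^{\otimes2})$, and it sends $\pi_{\hat\kappa}$ to $\pi_\kappa$. Hence $\|\bar g-\pi_\kappa\|_{L^1(\gamma^{\otimes2})}\le\epsilon$, and
\[
\limsup_N\E\min\big(1,|dP_{0,\nu}/dP_{0,\gamma}-\pi_\kappa(\zeta)|\big)\le C\epsilon
\]
under $P_{0,\gamma}$. Let $\epsilon\to0$. The last assertion follows from $\TV=\int(1-dP_{0,\nu}/dP_{0,\gamma})_+\,dP_{0,\gamma}$. \qed

\section{Replacement in total variation and Proof of Proposition \ref{P1}}
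We begin with a version of the reverse heat flow of \cite{EPRSY} that matches moments exactly.

\begin{Lemma}\label{reverse}
Fix an integer $J\ge3$. For all sufficiently small $t>0$ there is a probability density $q_t\le2p$ such that $q_t*\gamma_t$ and $p$ have the same moments up to order $2J-1$, and $\|q_t*\gamma_t-p\|_{L^1}\le C_Jt^J$.
\end{Lemma}
\begin{proof}
By Assumption \ref{as1}, $p$ is a Schwartz function, and its derivatives vanish almost everywhere on $\{p=0\}$. Put
\[
\tilde q_t=\sum_{j<J}\frac{(-t/2)^j}{j!}\,p^{(2j)}=(1+r)p .
\]
Then $\|r\|_{L^q(p)}\le C_qt$ for every $q$. A telescoping sum gives
\[
\partial_t(\tilde q_t*\gamma_t)=\frac12\,\frac{(-t/2)^{J-1}}{(J-1)!}\,p^{(2J)}*\gamma_t .
\]
So $\tilde q_t*\gamma_t-p$ has $L^1$ norm $O(t^J)$ and integrates to zero against polynomials of degree less than $2J$.

Since $|r|1_{|r|>1/2}\le2^{J-1}|r|^J$, we have $\int(1+|x|)^{2J}|r|1_{|r|>1/2}\,p\,dx\le Ct^J$. Fix a bounded interval $I_0$ of positive mass. Let $\chi$ be the polynomial of degree less than $2J$ such that $\int_{I_0}x^j\chi p\,dx=\int x^jr1_{|r|>1/2}\,p\,dx$ for all $j<2J$. Then $\sup_{I_0}|\chi|\le Ct^J$. The function $q_t=(1+r1_{|r|\le1/2}+\chi1_{I_0})p$ lies between $0$ and $2p$, has the same moments as $\tilde q_t$ up to order $2J-1$, and is within $Ct^J$ of $\tilde q_t$ in $L^1$.
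\end{proof}

Let $F:\R^M\to[-1,1]$ be measurable and put $F_t(H)=\E F(\lambda(H+\sqrt tW))$ for $H\in\cH$. This is a smooth function. We write $\partial_e$ for the derivative in the direction $E_e$.

\begin{Lemma}\label{signs}
Suppose that the vectors $\bu_i$ of $H\in\cH$ satisfy $\max_i\|\bu_i\|_\infty^2\le\beta$. Then for every $e$ and $m\ge1$,
\[
|\partial_e^mF_t(H)|\le C_m(N/t)^{m/2}\beta^{m/4}.
\]
\end{Lemma}
\begin{proof}
Gaussian integration by parts gives $\nabla^mF_t(H)=(N/t)^{m/2}\,\E[F(\lambda(H+\sqrt tW))\,\mathrm{He}_m(\sqrt NW)]$, where $\mathrm{He}_m$ is the Hermite tensor. By Bessel's inequality, the Hilbert--Schmidt norm on $\cH^{\otimes m}$ satisfies
\begin{equation}\label{bessel}
\|\nabla^mF_t(H)\|\le\sqrt{m!}\,(N/t)^{m/2}.
\end{equation}

For signs $\epsilon_1,\dots,\epsilon_M$, let $S=\sum_i\epsilon_i\bu_i\bu_i^T$ in (S). In (R) let $\bv_i$ be the corresponding right singular vectors, and let $S$ be block diagonal with blocks $\sum_i\epsilon_i\bu_i\bu_i^T$ and $I_N+\sum_i(\epsilon_i-1)\bv_i\bv_i^T$. These matrices form a group of orthogonal involutions. The map $B\mapsto SBS$ is an isometry of $\cH$ that preserves spectra and the law of $W$. So it preserves $F_t$. It also fixes $H$. Therefore
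\[
\partial_e^mF_t(H)=\big\langle\nabla^mF_t(H),(SE_eS)^{\otimes m}\big\rangle\qquad\text{for every }S .
\]
Average this identity over independent uniform signs. By the group property,
\[
\big\|\E_\epsilon(SE_eS)^{\otimes m}\big\|^2=\E_\epsilon\langle E_e,SE_eS\rangle^m .
\]
For $e=(a,b)$, the inner product is $S_{aa}S_{bb}+S_{ab}^2$ if $a\ne b$, and $S_{aa}^2$ if $a=b$. Its modulus is at most $|S_{aa}|+|S_{ab}|$. Recall that $a\le M$, and that $S_{ab}=0$ in (R). For $a,a'\le M$, the entry $S_{aa'}=\sum_i\epsilon_i\bu_i(a)\bu_i(a')$ has variance at most $\beta$. By Khintchine's inequality the last display is at most $C_m\beta^{m/2}$. Combining this with \eqref{bessel} proves the lemma.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{P1}.}
All laws used below have the form $q*\gamma_r$ with $q\le2p$ and $0\le r\le1$. Their densities and moments are bounded in terms of $p$ alone, so the exponent $\delta$ of Lemma \ref{apriori} can be fixed first. Put $J=\lceil12/\delta\rceil$, $m=2J$ and $t=N^{-\delta/4}$. Let $t_0$ be so small that Lemma \ref{reverse} applies at time $2t_0$, and let $\mu$ have density $q_{2t_0}$.

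Replacing $\nu$ by $q_t*\gamma_t$ changes the law of the matrix by at most $CN^2t^J\le C/N$ in total variation. It remains to compare the entry laws $q_t*\gamma_t$ and $\mu*\gamma_{2t_0}$. That is, we must compare the expectations of $F_t$ under the entry laws $q_t$ and $\mu*\gamma_{2t_0-t}$, uniformly in $F$. These two laws have variance $1-t$ and the same moments up to order $m-1$, because convolution with $\gamma_t$ acts invertibly on such moments.

We exchange the entries one at a time. All intermediate matrices are admissible. Let $H$ be one of them and let $H^{[e]}$ be $H$ with $\xi_e$ set to zero. Expand $F_t(H^{[e]}+N^{-1/2}\xi_eE_e)$ in $\xi_e$ up to order $m-1$. The expectation of the Taylor polynomial is the same for the two laws of $\xi_e$. The remainder is at most
\[
N^{-m/2}|\xi_e|^m\sup_{|v|\le N^{-1/2}|\xi_e|}\big|\partial_e^mF_t(H^{[e]}+vE_e)\big| .
\]
W.h.p.\ $|\xi_e|\le N^{1/4}$, and then Lemma \ref{apriori}(b) applies to all matrices in the supremum. By Lemma \ref{signs} on this event, and by \eqref{bessel} on its complement, the remainder has expectation at most $Ct^{-J}N^{-J\delta/2}\le CN^{-3}$. There are $O(N^2)$ entries, so the total error is $O(1/N)$. \qed

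\section{Linear statistics and Proof of Proposition \ref{P2}}
By Duhamel's formula, $\partial_e^mT_k$ is $O(|k|^m)$ times an average of sums of products of $m$ entries of unitary matrices. These unitary matrices are functions of $H$ that do not depend on $e$. For $e=(a,b)$, each of the indices $a$ and $b$ occurs $m$ times in each product. In particular
\[
|\partial_e^mT_k|\le C_m|k|^m,\qquad\sum_e|\partial_eT_k|^2\le Ck^2N .
\]

\noindent\textbf{Variance.} By the Efron--Stein inequality, an admissible $H$ satisfies
\[
\operatorname{Var}T_k\le\sum_e\E|T_k(H)-T_k(H^{[e]})|^2\le\frac CN\sum_e\E|\partial_eT_k(H^{[e]})|^2+Ck^4\le Ck^4 .
\]
In the last step we used $|\partial_eT_k(H^{[e]})-\partial_eT_k(H)|\le Ck^2N^{-1/2}|\xi_e|$.

\medskip
\noindent\textbf{Change of the entry law.} Let $\Phi$ be either $T_k$ or a fixed smooth compactly supported function of finitely many $T_k$, shifted by constants. Each term of $\partial_e^3\Phi$ contains three entries of unitary matrices, with $a$ and $b$ occurring three times each. Up to transposition it has the form $U_{aa}U'_{ab}U''_{bb}$ or $U_{ab}U'_{ab}U''_{ab}$, with a coefficient that does not depend on $e$. The sum over $a,b$ of the first form is at most $\|U'\|n$, and that of the second is at most $\sum_{a,b}|U_{ab}U'_{ab}|\le n$. In (S) the $N$ diagonal indices $e$ contribute $O(N)$. Hence
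\begin{equation}\label{third}
\Big|\sum_e\partial_e^3\Phi\Big|\le C_\Phi N .
\end{equation}

Following \cite{KY}, let $H^\theta$ have signal $A$ and i.i.d.\ entries of law $(1-\theta)\mu+\theta\mu'$. Let $m_j,m_j'$ be the moments of $\mu,\mu'$. Taylor expansion gives
\[
\frac d{d\theta}\E\Phi(H^\theta)=\sum_{j=3,4}\frac{m_j'-m_j}{j!\,N^{j/2}}\sum_e\E\,\partial_e^j\Phi\big((H^\theta)^{[e]}\big)+O(C_\Phi N^{-1/2}).
\]
Since $\xi_e$ is centered, $\E\partial_e^3\Phi((H^\theta)^{[e]})=\E\partial_e^3\Phi(H^\theta)+O(C_\Phi/N)$. With \eqref{third} we obtain
\begin{equation}\label{four}
|\E\Phi(H^1)-\E\Phi(H^0)|\le C_\Phi\big(|m_4-m_4'|+N^{-1/2}\big),
\end{equation}
where $C_\Phi\le C(1+|k|)^5$ for $\Phi=T_k$.

\medskip
\noindent\textbf{Proof of (a) and (b).} Changing the signal from $A$ to $A'$ changes $T_k$ by at most $C|k|\,\|A-A'\|_*$. Together with the variance bound and \eqref{four}, this gives (a).

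Under the hypothesis of (b), fix $k_0$. The vectors $(T_k-\E T_k(H_0'))_{|k|\le k_0}$ of $H_0$ and $H_0'$ are tight, and by \eqref{four} the Prokhorov distance between their laws tends to zero. By Strassen's theorem they can be coupled so that their difference tends to zero in probability. By (a), the remaining terms contribute $O(k_0^{-2})$ to $\E\fD$. Letting $k_0\to\infty$ slowly gives (b).

\medskip
\noindent\textbf{Proof of (c).} Take $H_0$ and $H_0'$ independent, with noise parts $X$ and $X'$. For $\theta\in[0,\pi/2]$ let
\[
H(\theta)=A\cos^2\theta+A'\sin^2\theta+X\cos\theta+X'\sin\theta .
\]
These matrices are admissible, so w.h.p.\ all $\lambda(H(\theta))$ are regular. The proof of (a) shows that $\E\fD(H(\theta),H_0)$ and $\E\fD(H(\theta),H_0')$ are bounded. W.h.p.\ both distances are $CN$-Lipschitz in $\theta$. Markov's inequality on a grid of mesh $N^{-1/2}$ shows that, with probability $1-o(1)$, both are at most $N^{3/4}$ for all $\theta$. We work on these events.

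Let $\epsilon=N^{-\delta/100}$, $x=\lambda(H_0)$ and $y=\lambda(H_0')$. Suppose that $x_i-y_i\ge\epsilon$ for some $i$; the opposite case is symmetric. By continuity there is $\theta$ such that $v=\lambda(H(\theta))$ has $v_i=E:=(x_i+y_i)/2$. Apply \eqref{reg} to $v$ with $\ell=(\epsilon/4)^8$. The points at distance more than $\epsilon/4$ from $E$ contribute at most $\ell^{-1/4}$ to the left side. So at least $2k$ of the $v_j$ lie within $\epsilon/4$ of $E$, where $k\ge cN\ell^{3/2}=cN\epsilon^{12}$.

Suppose that $k$ of them have index $j\ge i$. Let $f$ increase smoothly from $0$ at $E-\epsilon/2$ to $1$ at $E-\epsilon/4$. Then $\sum_jf(v_j)\ge i+k-1$ and $\sum_jf(y_j)\le i-1$. Otherwise $k$ of them have index $j\le i$, and we let $f$ increase from $0$ at $E+\epsilon/4$ to $1$ at $E+\epsilon/2$. Then $\sum_jf(x_j)\ge i$ and $\sum_jf(v_j)\le i-k$. In either case \eqref{test} gives $cN\epsilon^{12}\le C\epsilon^{-8}N^{3/4}$, which is false for large $N$.

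Hence $\|x-y\|_\infty\le\epsilon$ with probability $1-o(1)$. Since $x$ and $y$ are independent, there is a value $\bar\lambda$ of $y$ such that $\|x-\bar\lambda\|_\infty\le\epsilon$ with probability $1-o(1)$. Then also $\|y-\bar\lambda\|_\infty\le2\epsilon$ with probability $1-o(1)$. \qed

\section{The coupled flow and Proof of Proposition \ref{P3}}
In (S) let $\cJ=\{1,\dots,N\}$. In (R) let $\cJ=\{\pm1,\dots,\pm M\}$ and $x_{-j}=-x_j$. For $z=E+\mathrm i\eta$ define
\[
\mathcal L_z(x)=\sum_{j\in\cJ}\arg(z-x_j),\qquad h_z(x)=\frac1N\sum_{j\in\cJ}\frac\eta{|z-x_j|^2}.
\]
Up to a constant, $\mathcal L_z(x)$ is $\im\log\det(z-D(x))$. Let $\phi_t(a)$ and $\bar h_t(a)$ be the expectations of $\mathcal L_z$ and $h_z$ under $K_t(a,\cdot)$.

Throughout this section $E\in I$ and $\eta=N^{-\epsilon}$. The constant $\epsilon\in(0,\delta)$ is so small that $\eta^{-C}(N^{-c_1}+N^{-1})\ll\eta^2$ for each of the finitely many absolute powers $\eta^{-C}$ that occur below.

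\subsection{The expected logarithmic determinant}
\begin{Lemma}\label{track}
Let $a$ be a regular configuration, and let $b$ be a configuration with $\|a-b\|_\infty\le2N^{-c_1}$ and $\fD:=\fD(a,b)\le\eta^{-1}$. For $t\in[t_0/2,t_0]$,
\[
|\phi_t(a)-\phi_t(b)|\le C\fD\,\big(\eta+\bar h_t(a)\big)+\eta^2 .
\]
\end{Lemma}
\begin{proof}
For $\theta\in[0,1]$ put $A_\theta=D((1-\theta)a+\theta b)$ and
\[
G_\theta=\E(z-A_\theta-\sqrt tW)^{-1},\qquad\Omega_\theta=z-t\cS_0[G_\theta],\qquad\Gamma_\theta=(\Omega_\theta-A_\theta)^{-1}.
\]
Note that $\im\Omega_\theta\ge\eta$. Let $G$ be the random resolvent. Gaussian integration by parts gives
\[
(\Omega_\theta-A_\theta)G_\theta=1+t\,\E\big[(\cS[G]-\cS_0[G_\theta])G\big].
\]
By the Gaussian Poincar\'e inequality, the normalized block traces of $G$ have standard deviation at most $C\eta^{-2}/N$. Hence
\begin{equation}\label{GG}
\|G_\theta-\Gamma_\theta\|\le C\eta^{-4}/N .
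\end{equation}

\emph{Step 1: reduction to a linear statistic.} For block scalars with $\im\Omega\ge\eta$, define
\[
\Psi(\Omega,A)=\log\det(\Omega-A)+\frac Nt\,q(\Omega),
\]
where $q=(z-\omega_1)(z-\omega_2)$ in (R) and $q=\frac12(z-w)^2$ in (S). The domain is convex, and we use a continuous branch of the logarithm. The gradient of $\Psi$ in $\Omega$ at $(\Omega_\theta,A_\theta)$ consists of the block traces of $\Gamma_\theta-G_\theta$, so it is $O(\eta^{-4})$. The Hessian in $\Omega$ is $O(N\eta^{-2})$ everywhere. Also $\|\dot A_\theta\|=\|a-b\|_\infty$ and $\|\dot\Omega_\theta\|\le C\eta^{-2}\|a-b\|_\infty$. Therefore
\[
\frac d{d\theta}\Big[\E\log\det(z-A_\theta-\sqrt tW)-\Psi(\Omega_\theta,A_\theta)\Big]=\Tr\dot A_\theta(\Gamma_\theta-G_\theta)-\partial_\Omega\Psi\cdot\dot\Omega_\theta=O(\eta^{-6}N^{-c_1}).
\]

Next we compare $\Omega_0$ and $\Omega_1$ by a device from \cite{HT}. For $j=0,1$ put $\tilde\Gamma_j=(\Omega_j-A_0)^{-1}$ and $Z_j=\Omega_j+t\cS_0[\tilde\Gamma_j]$. The block traces of $\tilde\Gamma_1-\Gamma_1$ are differences of linear statistics of $a$ and $b$, with test functions of $C^8$ norm at most $\eta^{-C}$. By \eqref{test} and \eqref{GG}, $\|Z_j-z\|\le\eta^{-C}/N$. In particular $\im Z_j\ge\eta/2$. The matrix $\tilde\Gamma_j$ solves
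\[
\tilde\Gamma^{-1}=Z_j-A_0-t\cS_0[\tilde\Gamma],\qquad\im\tilde\Gamma<0 .
\]
This equation has a unique solution \cite{HRS}. The solution is the conditional expectation of the resolvent, at $Z_j$, of $A_0$ plus an operator-valued semicircular element. So it is $4\eta^{-2}$-Lipschitz in $Z_j$, and $\|\Omega_1-\Omega_0\|\le\eta^{-C}/N$. Taylor expansion at $\Omega_1$ now gives $|\Psi(\Omega_1,A_1)-\Psi(\Omega_0,A_1)|\le\eta^{-C}/N$.

Let $\omega_1,\omega_2,w$ refer to $\Omega_0$. We have shown that, up to an error of at most $\eta^2$, the difference $\phi_t(b)-\phi_t(a)$ equals
\begin{equation}\label{lin}
\im\big[\Psi(\Omega_0,A_1)-\Psi(\Omega_0,A_0)\big]=\sum_i\int_{a_i}^{b_i}\frac{\im w}{|w-\hat v|^2}\,\frac{d\hat v}{dv}\,dv .
\end{equation}

\emph{Step 2: $w$ stays away from the spectrum.} By \eqref{GG},
\[
\im\Omega_0=\eta+t\cS_0[-\im G_0]\ge t\cS_0[-\im\Gamma_0].
\]
In (R) the block traces of every resolvent satisfy $\Tr G_{22}-\Tr G_{11}=(N-M)/z$. So $\omega_1=\omega_2-t(1-c_N)/z$ and $\im\omega_1\ge\im\omega_2$. Lemma \ref{alg} therefore applies with $s=t$ and $\vartheta=1$. Since $|z|\ge c_0$ in (R), it gives $|\omega_1|+|\omega_2|\le C$. It follows that
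\[
|\im w|\le C(\im\omega_1+\im\omega_2)\le C(\eta+\bar h_t(a)).
\]
The lemma also gives $N^{-1}\sum_j|w-\hat a_j|^{-2}\le C$. If $|w-\hat a_i|\le\ell$ for some $i$ and some $\ell\in[N^{-\delta},1]$, then this sum is at least $c\ell^{-1/2}$ by \eqref{reg}. Hence $\min_i|w-\hat a_i|\ge c$.

Multiply the integrand in \eqref{lin} by a smooth cutoff that equals $1$ within a small constant distance of $\{a_i\}$ and vanishes at twice that distance. This does not change \eqref{lin}. The primitive of the product has $C^8$ norm at most $C|\im w|$, so \eqref{test} bounds \eqref{lin} by $C\fD|\im w|$.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
Let $u=x-y$. The noise cancels, so $u$ is continuously differentiable. In (S),
\[
\dot u_i=-\frac1N\sum_{j\ne i}\frac{u_i-u_j}{(x_i-x_j)(y_i-y_j)},
\]
and in (R),
\[
\dot u_i=-\frac1{2N}\sum_{j\in\cJ\setminus\{\pm i\}}\frac{u_i-u_j}{(x_i-x_j)(y_i-y_j)}-\frac{N-M}{2N}\,\frac{u_i}{x_iy_i}.
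\]
All the denominators are positive. In (R), the missing summand $j=-i$ would be $u_i/(2x_iy_i)$, which the last term dominates. Thus in both models, at an index $i\le M$ with $u_i=\|u\|_\infty$,
\begin{equation}\label{max}
\dot u_i\le-\frac1{2N}\sum_{j\in\cJ\setminus\{i\}}\frac{u_i-u_j}{(x_i-x_j)(y_i-y_j)}\le0 .
\end{equation}
The reverse inequalities hold if $-u_i=\|u\|_\infty$. So $\|u(t)\|_\infty$ is non-increasing.

With probability $1-o(1)$, the initial data $a=x(0)$ and $b=y(0)$ satisfy the hypotheses of Lemma \ref{track}. We condition on such data. Then $\|u(t)\|_\infty\le2N^{-c_1}\le\eta$ for all $t$.

\medskip
\noindent\textbf{Fluctuations.} Fix $t\in[t_0/2,t_0]$ and $E\in I$. The process $r\mapsto\phi_{t-r}(x(r))$ is a martingale, and so is the one built from $y$. By It\^o's formula,
\[
\mathcal L_z(x(t))-\mathcal L_z(y(t))=\phi_t(a)-\phi_t(b)+\sigma\int_0^t\big[\nabla\phi_{t-r}(x(r))-\nabla\phi_{t-r}(y(r))\big]\cdot dB(r),
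\]
where $\sigma^2\le2/N$. The gradient of $H\mapsto\log\det(z-H)$ is minus the resolvent, which is $\eta^{-2}$-Lipschitz in the Frobenius norm. So $\nabla\phi_{t-r}$ is $C\eta^{-2}$-Lipschitz, and the stochastic integral has quadratic variation at most $C\eta^{-4}\|u(0)\|_\infty^2$. It is therefore at most $\eta^2$ w.h.p. By Gaussian concentration, $|h_z(x(t))-\bar h_t(a)|\le\eta$ w.h.p. Lemma \ref{track} now gives
\begin{equation}\label{Ldiff}
|\mathcal L_z(x(t))-\mathcal L_z(y(t))|\le C\fD_0\,\big(\eta+h_z(x(t))\big)+3\eta^2 .
\end{equation}
The paths are H\"older continuous, as spectra of matrix Brownian motions. A union bound over a polynomial grid shows that w.h.p.\ \eqref{Ldiff} holds for all $t\in[t_0/2,t_0]$ and $E\in I$.

Without the conditioning, $x(t)$ is the spectrum of a path of admissible matrices. So w.h.p.\ it is regular for all $t\le t_0$. We work on all these events.

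\medskip
\noindent\textbf{The maximum principle.} Let $t\in[t_0/2,t_0]$, let $i\le M$ satisfy $u_i=\|u\|_\infty$, and take $z=x_i+\mathrm i\eta$. The case $-u_i=\|u\|_\infty$ is symmetric. We have
\[
\mathcal L_z(x)-\mathcal L_z(y)=\sum_{j\in\cJ}\varpi_ju_j,\qquad\varpi_j=\int_0^1\frac{\eta\,d\theta}{|z-y_j-\theta u_j|^2}.
\]
Since $\|u\|_\infty\le\eta$, the weight $\varpi_j$ is comparable to $\eta/((x_i-x_j)^2+\eta^2)$. For the same reason, $(x_i-x_j)(y_i-y_j)\le2((x_i-x_j)^2+\eta^2)$. Hence $\sum_j\varpi_j$ is comparable to $Nh_z(x)$, and $h_z(x)\ge c_0\sqrt\eta$ by \eqref{reg}. In particular, the right side of \eqref{Ldiff} is at most $C(\fD_0+\eta)N^{-1}\sum_j\varpi_j$. From \eqref{max} we get
\[
\dot u_i\le-\frac c{N\eta}\sum_j\varpi_j(u_i-u_j)\le-\frac{c\sum_j\varpi_j}{N\eta}\Big(u_i-\frac{C(\fD_0+\eta)}N\Big).
\]
The factor in front of the bracket is at least $c\eta^{-1/2}$. The function $\|u(t)\|_\infty$ is locally Lipschitz, and almost everywhere its derivative is attained at a maximizing index. So the positive part of $\|u(t)\|_\infty-C(\fD_0+\eta)/N$ decays at rate $c\eta^{-1/2}$ on $[t_0/2,t_0]$. We conclude that
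\[
\|u(t_0)\|_\infty\le\frac{C(\fD_0+\eta)}N+\exp(-ct_0\eta^{-1/2}).
\]
Since $\eta=N^{-\epsilon}$, this proves the proposition. \qed

\section{Proof of Lemma \ref{apriori}}
Let $H$ be admissible, with entry variance $s$, and let $G(z)=(z-H)^{-1}$. Let $\cM=\cM(z)$ be the unique solution of the matrix Dyson equation
\begin{equation}\label{mde}
\cM^{-1}=z-A-s\,\cS[\cM],\qquad\im\cM<0,\qquad z=E+\mathrm i\eta,\ \eta>0 .
\end{equation}
It is a symmetric matrix, and $\cM(z)=\int(z-x)^{-1}V(dx)$ for a positive matrix-valued measure $V$ of total mass $I_n$ and uniformly bounded support. Put $\rho=n^{-1}\Tr V$.

We use the following consequence of \cite[Theorem 2.1 and Corollary 2.3]{EKS}. It requires only that $\|A\|$ be bounded and that the entries be independent with bounded moments. There is $\delta>0$, which we may take smaller than $1/20$, such that w.h.p.
\begin{equation}\label{eks}
\operatorname{Spec}H\subset\operatorname{supp}\rho+[-N^{-\delta},N^{-\delta}],\qquad\max_a|G_{aa}(z)-\cM_{aa}(z)|\le N^{-1/4},
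\end{equation}
the second bound for all bounded $z$ with $\eta\ge N^{-\delta}$. In particular $\|H\|\le L$ w.h.p.

\subsection{The smallest singular value}
Consider model (R). A linear combination with a unit coefficient vector of independent variables with bounded densities has a bounded density \cite[Theorem 1.2]{RV}. The columns of $Y$ are independent, so $\mathbb P(\|Y^*v\|\le2r)\le(Cr)^N$ for each unit vector $v\in\R^M$. A union bound over an $(r/L)$-net of the sphere gives
\[
\mathbb P(\lambda_M\le r,\ \|Y\|\le L)\le(3L/r)^M(Cr)^N .
\]
By Assumption \ref{as2}, this is exponentially small for a small constant $r=c_0$. So w.h.p.\ all $\lambda_i$ lie in $I$.

Let $\mathcal U$ be the convex set of $z$ with $0<\eta\le1$ and $|E|\le2L$, and in (R) also $E\ge c_0/4$.

\subsection{Boundedness of $\cM$}
We claim that $\|\cM\|\le K$ on $\mathcal U$ for a constant $K$. Since $\|\cM\|\le1$ at $\eta=1$, by continuity it suffices to show that $\|\cM(z)\|\le2K$ implies $\|\cM(z)\|\le K$. In this subsection, constants in $O(\cdot)$ may depend on $K$, while $C$ does not.

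Put $\Omega=z-s\cS_0[\cM]$ and $\Gamma=(\Omega-A)^{-1}$. Then $\Gamma^{-1}=\cM^{-1}+sN^{-1}\Pi(\cM)$, so $\Gamma=\cM+O(1/N)$. In (R), subtract the traces of the two diagonal blocks of $\cM^{-1}\cM=I_n$ and use the symmetry of $\cM$. This gives $\Tr\cM_{22}-\Tr\cM_{11}=(N-M)/z$. Hence $\omega_1=\omega_2-s(1-c_N)/z$, and $\im\omega_2\le\im\omega_1\le C\im\omega_2$ on $\mathcal U$. The last inequalities are trivial in (S).

From \eqref{mde},
\[
-\im\cM=\cM\big(\im\Omega+sN^{-1}\Pi(-\im\cM)\big)\cM^* .
\]
So $\|\im\cM\|=O(\im\omega_1)$, and then $\im\cM=\im\Gamma+O(\im\omega_1/N)$. Since $\im\Omega=\eta+s\cS_0[-\im\cM]$, Lemma \ref{alg} applies with $\vartheta=1+O(1/N)$. It gives $\Theta(w)<1+\tau/2$ for large $N$.

On the other hand, suppose that $|w-\hat d_i|\le\tau'\le\tau$. Then for all $j$,
\[
|w-\hat d_j|^2\le(1+3\tau'/\tau)\big((\hat d_i-\hat d_j)^2+\tau^2\big).
\]
If $\tau'$ is small in terms of $\tau$, Assumption \ref{as3} gives $\Theta(w)\ge1+\tau/2$. We conclude that $\min_i|w-\hat d_i|\ge\tau'$.

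In (S) this says that $\|\Gamma\|\le1/\tau'$. In (R), Lemma \ref{alg} also bounds $N^{-1}\Tr\Gamma_{11}$, hence $\omega_2$, $\omega_1$ and $N^{-1}\Tr\Gamma_{22}$, by $C$. The formulas in the proof of that lemma then bound $\Gamma$ by $C$, except for the eigenvalue $1/\omega_2$ of $\Gamma_{22}$ on the kernel of $R$. This eigenvalue has multiplicity at least $N-M\ge cN$, so it is bounded by the bound on the trace. Thus $\|\cM\|\le C+O(1/N)$, and the claim holds with $K=C+1$.

\subsection{A lower bound near the support}
Let $Q(z)=\eta^{-1}\im(z-s\cS[\cM])$ and $\mathcal K[B]=s\cS[\cM B\cM^*]$. The map $\mathcal K$ preserves positivity, and \eqref{mde} gives
\[
Q=1+\mathcal K[Q],\qquad-\eta^{-1}\im\cM=\cM Q\cM^* .
\]
In particular $\mathcal K[Q]\le(1-\|Q\|^{-1})Q$. So $(1-\mathcal K)^{-1}$ is given by the Neumann series and preserves positivity. Its norm on Hermitian matrices is $\|(1-\mathcal K)^{-1}[1]\|=\|Q\|$. By the integral representation, $\|\cM'\|\le\eta^{-1}\|\im\cM\|\le C\|Q\|$ on $\mathcal U$. For a directional derivative $\partial$ in $z$ we get
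\[
\|\partial Q\|=\big\|(1-\mathcal K)^{-1}(\partial\mathcal K)[Q]\big\|\le C\|Q\|^3 .
\]
Hence $\|Q\|^{-2}$ is Lipschitz on $\mathcal U$.

Put $\mathfrak q(z)=\int|z-x|^{-2}\rho(dx)=n^{-1}\Tr\cM Q\cM^*$. Since $\|\cS[B]\|\le2N^{-1}\Tr B$ for $B\ge0$, we have $c\,\mathfrak q\le\|Q\|\le1+C\mathfrak q$. For $\rho$-almost every $x$, $\liminf_{\eta\downarrow0}\rho([x-\eta,x+\eta])/\eta>0$, and so $\mathfrak q(x+\mathrm i\eta)\to\infty$ as $\eta\downarrow0$. Such points are dense in the support. The Lipschitz bound therefore gives
\begin{equation}\label{qlow}
1+C\mathfrak q(z)\ge c\,|z-x|^{-1/2}
\end{equation}
for $z\in\mathcal U$ and every $x\in\operatorname{supp}\rho$ within $c_0/2$ of $I$.

\subsection{Conclusion}
Take $z=\lambda_i+\mathrm i\ell$ with $N^{-\delta}\le\ell\le1$. By \eqref{eks} and \eqref{qlow},
\[
\frac1n\sum_{\lambda\in\operatorname{Spec}H}\frac1{(\lambda_i-\lambda)^2+\ell^2}\ge\mathfrak q(z)-\ell^{-1}N^{-1/4}\ge c\ell^{-1/2}-C,
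\]
where eigenvalues are counted with multiplicity. In (R), the zero and negative eigenvalues contribute $O(1)$. This proves \eqref{reg} for $\ell$ below a small constant. For larger $\ell$ it follows from the boundedness of the spectrum, after decreasing $c_0$. This proves (a).

For (b), let $G'$ be the resolvent of $H'$, let $\lambda_i'=\lambda_i(H')$, and take $z=\lambda_i'+\mathrm i\eta$ with $\eta=N^{-\delta}$. By Weyl's inequality, $z\in\mathcal U$. Moreover $\|G'(z)-G(z)\|\le N^{-1/5}\eta^{-2}\le1$. The spectral decomposition and \eqref{eks} give, for $a\le M$,
\[
\bu_i(a)^2\le2\eta\,|\im G'_{aa}(z)|\le2\eta\,(\|\cM(z)\|+2)\le CN^{-\delta}.
\]
This completes the proof. \qed

\end{document}
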